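\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ind}{ind}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hd}{\mathcal{H}^2}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}

\begin{document}

\title[Energy quantization for maps of bounded index]{Energy Quantization for Circle-Valued $p$-Harmonic Maps of Bounded Index on Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that stationary $p$-harmonic maps from a closed four-manifold to $S^1$, with energy $O((2-p)^{-1})$ and bounded Morse index, concentrate as $p\to 2$ on a stationary integral $2$-varifold. This answers, in dimension four, the analog for the $p$-energy of a question of Pigati and Stern on Ginzburg-Landau vortices. As an application, the two-parameter min-max construction for the $p$-energy yields integral varifolds along every sequence $p\to 2$.
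\end{abstract}

\maketitle

\section{Introduction}

In \cite{St1}, \cite{St2}, Stern applied min-max methods to the Ginzburg-Landau energies
$$E_{\epsilon}(u)=\int_M\frac{|du|^2}{2}+\frac{(1-|u|^2)^2}{4\epsilon^2},\qquad u:M^n\to\mathbb{C},$$
and obtained a nontrivial stationary, rectifiable $(n-2)$-varifold in the limit $\epsilon\to 0$ (see also \cite{Ch}). What separates this from a p.d.e.\ proof of Almgren's existence theorem in codimension two is the integrality of the varifold.

Integrality holds for minimizers \cite{LR} and on planar domains \cite{CM}. For general solutions it is false: Pigati and Stern \cite{PS} showed that the possible normalized densities are $\{1\}\cup[2,\infty)$. Their examples come from the helical filaments of \cite{DDMR}, which wind around each other at distance $\epsilon^{t}$, $0<t<1$, and they asked whether a bound on the Morse index restores integrality. Stability has recently been used to classify planar solutions \cite{LZ} and three-dimensional limits in the abelian Higgs model \cite{BGH}, but neither setting exhibits this interaction between scales.

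We study the question for the scale-invariant companion of $E_\epsilon$ considered in \cite{St3}, the $p$-energy
$$\mathcal{E}_p(u)=\frac1p\int_M|du|^p,\qquad u\in W^{1,p}(M,S^1),\quad p<2.$$
A map is \emph{stationary $p$-harmonic} if it is critical both for the variations $e^{it\varphi}u$ and for the variations $u\circ\Phi_t^{-1}$, where $\Phi_t$ is the flow of a smooth vector field $X$. Since $\mathcal{E}_p$ is convex along the former, any instability comes from the quadratic form
$$Q(X):=\frac{d^2}{dt^2}\Big|_{t=0}\mathcal{E}_p(u\circ\Phi_t^{-1}).$$
We let $\ind(u)$ be the largest dimension of a space of vector fields on which $Q$ is negative definite. We call $u$ \emph{stable} in an open set if $Q(X)\geq 0$ for all $X$ supported there.

Let $M^n$ be closed and oriented, let $p_k\uparrow 2$, and let $u_k$ be stationary $p_k$-harmonic maps with
\begin{equation}\label{ebd}
\sup_k\,(2-p_k)\int_M|du_k|^{p_k}<\infty.
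\end{equation}
By the main theorem of \cite{St3}, along a subsequence
\begin{equation}\label{limit}
(2-p_k)|du_k|^{p_k}dv_g\rightharpoonup \|V\|+|h|^2dv_g,
\end{equation}
where $h$ is a harmonic one-form and $V$ is a stationary, rectifiable $(n-2)$-varifold of density at least $2\pi$. It is also shown there that the density lies in $2\pi\mathbb{N}$ when $n=2$. Our main result is the following.

\begin{thm}\label{main}
Let $(M^4,g)$ be closed and oriented, and let $u_k$ be stationary $p_k$-harmonic maps to $S^1$ satisfying \eqref{ebd} and \eqref{limit}. If $\ind(u_k)$ is bounded, or more generally if
\begin{equation}\label{indbd}
(2-p_k)\log(1+\ind(u_k))\to 0,
\end{equation}
then $\frac{1}{2\pi}V$ is a stationary integral varifold.
\end{thm}

Nothing is assumed about the singular sets of the $u_k$. They may branch, meet along junctions, be joined by necks, and carry degrees of either sign.

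\begin{remark}\label{short}
We do not settle the question of \cite{PS} for $E_\epsilon$ itself, and we do not treat $n\geq 5$. For $E_\epsilon$, the variations of Section \ref{jacsec} also dilate the vortex cores. This adds a positive term which we cannot remove without knowing the solutions at scale $\epsilon$. For $n\geq 5$, the inequality \eqref{LH} no longer forces a case of equality.
\end{remark}

In \cite{St3}, the two-parameter min-max scheme of \cite{St1}, \cite{St2} is used to produce stationary $p$-harmonic maps at a level $c_p(M)$ comparable to $(2-p)^{-1}$. We check that these maps can be chosen with index at most two, and obtain

\begin{thm}\label{minmax}
Let $(M^4,g)$ be closed and oriented. For every $p<2$ close to $2$ there is a stationary $p$-harmonic map $u_p:M\to S^1$ with $\int_M|du_p|^p=c_p(M)$ and $\ind(u_p)\leq 2$. For every sequence $p_k\uparrow 2$ along which \eqref{limit} holds, $\frac1{2\pi}V$ is a stationary integral varifold. It is nontrivial if $b_1(M)=0$.
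\end{thm}

To describe the proof, consider a thin cluster of nearly parallel vortex sheets, with total degree $q$ and energy density $\theta$. A Pohozaev identity gives $\theta=2\pi q^2-2\tr A$, where the nonnegative tensor $A$ records the energy spent on oscillations along the cluster. We stretch the cluster in a tangent direction $v$ while dilating it in the normal directions. Stability then gives a condition of Legendre-Hadamard type,
\begin{equation}\label{LH}
A(v,v)\leq \tfrac12\tr A\qquad\text{for all unit }v.
\end{equation}
On a two-dimensional cluster, this excludes helices but allows isotropic patterns. However, it must then be an equality, so that every trace-free linear strain is asymptotically a Jacobi field. This has two consequences. First, the oscillation energy cannot concentrate. Second, at any scale where a cluster separates into sheets of degrees $q_\alpha$, the sheets are graphs of quadratic polynomials. This is compatible with their logarithmic interaction only if $(\sum q_\alpha)^2=\sum q_\alpha^2$. Summing over scales gives $\theta=2\pi q^2$.

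Several tools come from earlier work. Passing stability to vortex limits through inner variations goes back to Serfaty \cite{Se} and Le \cite{Le}, and the interaction law for nearly parallel filaments is that of \cite{CJ}, \cite{DDMR}. Lemma \ref{const} is a form of Allard's strong constancy lemma \cite{Al2}. The slicing in Section \ref{gensec} follows the pattern of \cite{Al1}, \cite{HT}, and the use of the monotonicity formula at three centers follows \cite{NV}. The index estimate of Section \ref{mmsec} adapts the deformation of Marques and Neves \cite{MN}.

\section{Approximate Jacobi Fields From Long-Wave Variations}\label{jacsec}

We take $p\in[\frac32,2)$, write $\sigma:=2-p$, usually omit the index $k$, and pass to subsequences freely. For a stationary $p$-harmonic map $u$ in dimension four, set
$$j:=u^1du^2-u^2du^1,\quad e:=\frac{|j|^p}{p},\quad G:=|j|^{p-2}j\otimes j,\quad T:=e\,\mathrm{Id}-G.$$
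Then $\dv(|j|^{p-2}j)=0$ and $\dv T=0$. Let $S$ be the singular set of $u$. Away from $S$, $j$ is locally the differential of a $C^1$ $p$-harmonic function. We put
$$\mu:=\sigma|j|^pdv_g,\qquad \Theta(x,r):=\frac{\mu(B_r(x))}{\pi r^{4-p}},\qquad\tilde\Theta(x,r):=e^{Cr}\Theta(x,r).$$
We use two facts from \cite{St3}, with constants independent of $p$: the monotonicity formula
\begin{equation}\label{mono}
\frac{d}{dr}\tilde\Theta(x,r)\geq c\,\sigma r^{p-4}\int_{\partial B_r(x)}G(\nu,\nu),
\end{equation}
and the lower bound $\Theta(x,r)\geq c$ for $x\in S$. When $\sigma\int|j|^p$ is bounded, these and a Vitali covering give, locally,
\begin{equation}\label{mink}
\mathrm{Vol}(\{\dist(\cdot,S)\leq\rho\})\leq C\rho^p.
\end{equation}
The next two statements are proved in the appendix.

\begin{prop}\label{grad}
Let $u$ be stationary $p$-harmonic on $B_2\subset\R^4$, for a metric smoothly close to the Euclidean one, with $\mu(B_2)\leq C_0$. For $x\in B_1$ and $d:=\min\{1,\dist(x,S)\}$,
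$$|j(x)|\leq C(C_0)\,(d^{-1}+\sigma^{-1/p}d^{-1/2}).$$
\end{prop}

\begin{lem}\label{const}
Let $\mathcal{P}$ be $\Delta$ or $(\partial_1+i\partial_2)^2$, and let $f_k$ be bounded in $L^1$ of a planar disk. Suppose that $\mathcal{P}f_k=\sum_{|\alpha|\leq2}\partial^\alpha F_{k,\alpha}$, where the $F_{k,\alpha}$ are measures of bounded mass, and the mass tends to zero when $|\alpha|=2$. Then a subsequence of $f_k$ converges to the same function in distributions and locally in measure. If $f_k\geq0$, it converges in $L^1_{loc}$.
\end{lem}

We call a sequence of stationary $p$-harmonic maps with $p\to2$ \emph{admissible} if the maps are defined on balls exhausting $\R^4$, and there are $c,C>0$ such that on each fixed ball, for large $k$, the metric is $\sigma^{100}$-close to the Euclidean one in $C^2$ and
\begin{equation}\label{adm}
\Theta(x,r)\leq C,\qquad \Theta(x,r)\geq c\ \text{ for }x\in S,\qquad |j(x)|\leq \frac{C}{\dist(x,S)}.
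\end{equation}
By Proposition \ref{grad}, blow-ups in normal coordinates at singular points, at scales $r\leq e^{-\gamma/\sigma}$ with $\gamma>0$ fixed, are admissible. Further magnification preserves admissibility. By \eqref{adm}, the support of a weak limit of $\mu$ is the local Hausdorff limit of $S$. By \eqref{mink}, $j$ is bounded in $L^{5/4}_{loc}$.

For admissible sequences we use Euclidean formulas. The first variation is $\int T:\nabla Y=0$. By stationarity, $Q$ may be computed along $x+tX$, that is, from $\frac1p\int|j(\mathrm{Id}+t\nabla X)^{-1}|^p\det(\mathrm{Id}+t\nabla X)$. With $M=\nabla X$ and $N=\nabla Y$, this gives
\begin{equation}\label{Q}
\begin{split}
Q(X,Y)=\int\ & G:(MN^T+MN+NM)-\sigma\frac{(G:M)(G:N)}{\tr G}\\
&-(\tr M)\,G:N-(\tr N)\,G:M+e\,(\tr M\tr N-\tr MN).
\end{split}
\end{equation}
The metric changes the integrand in \eqref{Q} by at most $C\sigma^{100}e\,(|X|+|\nabla X|)(|Y|+|\nabla Y|)$, and similarly for the first variation. Since $\sigma e$ has bounded density ratios, these errors are negligible in every estimate below, and we omit them.

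Write $x=(y,z)\in\R^2\times\R^2$, call $y$ horizontal and $z$ vertical, and let $\Pi:=\{z=0\}$. Disks in either factor are denoted $D_r$, and $\vartheta$ is the angle in the $z$-plane. Set
$$\tau:=G(e_1,e_1)+G(e_2,e_2),\qquad a(y):=\int_{D_1}\tau\,dz,\qquad E(y):=\sigma\int_{D_1}|j|^pdz.$$
We record three consequences of the variation formulas. For horizontal $v$ and compactly supported $\psi=\psi(z)$,
\begin{equation}\label{slice}
\partial_v\int e\psi\,dz=\sum_{b=1}^2\partial_b\int G(v,e_b)\psi\,dz-\int G(v,\nabla\psi)\,dz.
\end{equation}
For any constant vector $v$ and function $\psi(x)$,
\begin{equation}\label{cost}
Q(\psi v)\leq\int G(v,v)|\nabla\psi|^2.
\end{equation}
Finally, let $s$ be a trace-free symmetric endomorphism of the horizontal plane, extended by zero. If $\nabla X=s$ on the support of $\psi$, then \eqref{Q} and the first variation in the direction $\psi\,sv$ give
\begin{equation}\label{pair}
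Q(X,\psi v)=\int 2G(v,s\nabla\psi)-(G:s)\,\partial_v\psi+O\Big(\sigma\int\tau|\nabla\psi|\Big).
\end{equation}

\begin{lem}\label{far}
Suppose that for an admissible sequence $S$ converges locally to $\R^2\times Z$, with $Z$ finite and nonempty. Then $j\to\sum_{w\in Z}q_w\,d\vartheta(z-w)$ locally uniformly off $\R^2\times Z$, for some integers $q_w$.
\end{lem}

\begin{proof}
By \eqref{adm} and the $C^{1,\alpha}$ estimates for $p$-harmonic functions \cite{To}, $j$ converges locally uniformly off $\R^2\times Z$ to a closed form $j_\infty$ with periods in $2\pi\mathbb{Z}$ and $|j_\infty|\leq C/\dist(z,Z)$. The $L^{5/4}$ bound gives $\dv j_\infty=0$ on all of $\R^4$. Thus $j_\infty-\sum q_w\,d\vartheta(z-w)=d\varphi$, where $\varphi\in W^{1,1}_{loc}(\R^4)$ is harmonic. Since $|d\varphi|\leq C/\dist(z,Z)$, the mean value property on large balls shows $d\varphi=0$.
\end{proof}

We call an admissible sequence \emph{thin} if it is eventually stable in each fixed ball, if $\mu\rightharpoonup\theta\,\Hd|_\Pi$ with $\theta>0$, and if for every $R$
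\begin{equation}\label{thin}
\limsup_k\int_{B_R}\tau<\infty,\qquad \lim_{\delta\to0}\limsup_k\int_{D_R\times D_\delta}e|z|^2=0.
\end{equation}
By Lemma \ref{far}, $j\to q\,d\vartheta$ off $\Pi$ for an integer $q$. The central estimate of this section is the following.

\begin{prop}\label{jac}
For a thin sequence, $\kappa:=\pi q^2-\theta/2$ is nonnegative. For each trace-free symmetric $s$ there are fields $X^s=X^s_k$, supported in balls where $u_k$ is stable, such that
$$X^s=sy\ \text{ on }D_3\times D_2,\qquad Q(X^s)\to0.$$
Moreover, $a\to\kappa$ and $E\to\theta$ in $L^1(D_2)$.
\end{prop}

\begin{proof}
Let $A$ be the weak limit of the matrix-valued measures $\big(\int_{D_1}G(e_b,e_c)dz\big)_{b,c\leq2}\,dy$. The horizontal part of $j$ tends to zero off $\Pi$, so $D_1$ may be replaced here by any $D_\delta$. Fix a radial cutoff $\chi(z)$ equal to $1$ on $D_2$, a horizontal unit vector $v$, and $\varphi,\lambda\in C_c^\infty(\R^2)$. Consider
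$$X=\chi(z)\big(\varphi(y)v+\lambda(y)z\big).$$
We split the variation integrals at $|z|=\delta$, and let $k\to\infty$ and then $\delta\to0$.

On $\{|z|>\delta\}$, the integrands converge to those for the map $e^{iq\vartheta}$ with $p=2$. The diffeomorphism $x+tX$ preserves $\vartheta$. It takes the tube $\{|z|\leq\delta\}$ to the tube with radius $\delta(1+t\lambda(y))$ over the point $y+t\varphi(y)v$. The energy of $e^{iq\vartheta}$ outside the tube therefore changes by
$$-\pi q^2\int\log(1+t\lambda)\,(1+t\partial_v\varphi)\,dy.$$
So the outer region contributes $-\pi q^2\int\lambda$ to the first variation and $\pi q^2\int(\lambda^2-2\lambda\partial_v\varphi)$ to the second.

On $\{|z|<\delta\}$ we have $\nabla X=v\otimes\nabla\varphi+\lambda I_z+z\otimes\nabla\lambda$, where $I_z$ is the vertical projection. The last summand produces only terms bounded by $C(e|z|^2+\tau^{1/2}(e|z|^2)^{1/2})$, and these disappear by \eqref{thin}. Note that $2e-G:I_z=\sigma e+\tau$. Taking $\varphi=0$, the inner first variation is $\int\lambda(\sigma e+\tau)$, and we find
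\begin{equation}\label{poh}
\tr A=(\pi q^2-\theta/2)\,dy=\kappa\,dy.
\end{equation}
In particular $\kappa\geq0$, and $A$ has a bounded density. Up to the same errors and $O(\sigma\tau)$, the inner integrand of \eqref{Q} is
$$G(v,v)|\nabla\varphi|^2-4\lambda G(v,\nabla\varphi)+(\lambda^2+2\lambda\partial_v\varphi)(\sigma e+\tau)-p\sigma e\lambda^2.$$
Adding the two regions and using \eqref{poh}, we get
\begin{equation}\label{limQ}
0\leq\lim_kQ(X)=\int A(v,v)|\nabla\varphi|^2-4\lambda A(v,\nabla\varphi)+2\kappa\lambda^2.
\end{equation}

Take $\varphi=N^{-1}\varphi_0\cos(Nv\cdot y)$ and $\lambda=-\frac12\varphi_0\sin(Nv\cdot y)$, and let $N\to\infty$. This gives $A(v,v)\leq\kappa/2$ almost everywhere, which is \eqref{LH}. As $A$ is a $2\times2$ matrix of trace $\kappa$, we must have $A=\frac\kappa2\mathrm{Id}$. So \eqref{limQ} becomes
$$\lim_kQ(X)=\frac\kappa2\int(\partial_{v^\perp}\varphi)^2+(\partial_v\varphi-2\lambda)^2.$$
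Now take $\varphi=\psi_1(y\cdot v)\psi_2(y\cdot v^\perp/R)$ and $\lambda=\frac12\partial_v\varphi$, where $\psi_1,\psi_2$ have compact support and $\psi_1(t)=t$, $\psi_2(t)=1$ for $|t|\leq3$. The limit is $O(1/R)$. Letting $R\to\infty$ slowly with $k$, we obtain fields equal to $(y\cdot v)v+z/2$ on $D_3\times D_2$ whose second variation tends to zero. By stability, $Q^{1/2}$ is a seminorm. Subtracting the fields for $v$ and $v^\perp$ and multiplying by a constant, we obtain $X^s$.

For the last assertion, let $\chi_1(z)$ equal $1$ on $D_1$ and have support in $D_2$. Put $A_{bc}:=\int\chi_1G(e_b,e_c)dz$ and $\bar a:=A_{11}+A_{22}$, so that $\bar a-a\to0$ uniformly on $D_3$. For $\varphi\in C_c^\infty(D_3)$ and horizontal $v$, the Cauchy-Schwarz inequality and \eqref{cost} give
$$|Q(X^s,\varphi\chi_1v)|\leq o(1)\|\varphi\|_{C^1}.$$
By \eqref{pair}, $\dv(2sAv)-\partial_v(A:s)\to0$ in the dual of $C^1_c(D_3)$. Letting $s$ and $v$ run through bases, we see that
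$$\partial_1\bar a-2\partial_2A_{12},\qquad\partial_2\bar a-2\partial_1A_{12},\qquad\partial_2A_{11},\qquad\partial_1A_{22}$$
all tend to zero in this dual norm. By the Hahn-Banach theorem, each has the form $F_0+\dv F_1$ for measures of vanishing mass. Both $(\partial_1^2-\partial_2^2)\bar a$ and $\partial_1\partial_2\bar a$ are combinations of first derivatives of these four expressions. So Lemma \ref{const} applies with $\mathcal{P}=(\partial_1+i\partial_2)^2$, and $a\to\kappa$ in $L^1(D_2)$. The statement for $E$ follows from \eqref{slice} with $\psi=\sigma\chi_1$ and Lemma \ref{const} with $\mathcal{P}=\Delta$.
\end{proof}

\section{Energy Quantization for Thin Sequences}

In this section we prove

\begin{thm}\label{thinthm}
For every thin sequence, $\theta=2\pi q^2$.
\end{thm}

We first show that the slices of $S$ vary in a Lipschitz way where $a$ is controlled. Let $\MM$ be the maximal operator in $y$, with $a$ extended by zero outside $D_2$, and let $a_t(y)$ be $1$ plus the average of $a$ over $D_t(y)$. Fix a mollifier $\eta\geq0$ supported in $D_1$ and positive on $\overline{D}_{1/2}$. For $\psi\in C_c^\infty(\R^2)$, $b>0$, a center $z_0$ and a small scale $\rho$, set
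$$\langle\psi\rangle(y):=\sigma\int\eta_{b\rho}(y-y')\,\psi\Big(\frac{z-z_0}{\rho}\Big)\,e(y',z)\,dy'dz.$$
Test $\dv T=0$ with the weight in this integral times a horizontal unit vector $v$. Using $|G(v,\cdot)|\leq(\tau\tr G)^{1/2}$ and \eqref{adm}, we find
\begin{equation}\label{dg}
|\langle\psi\rangle|\leq C,\qquad|\nabla\langle\psi\rangle|\leq\frac C\rho\min\{1,(\sigma a_{b\rho})^{1/2}\},
\end{equation}
where $C$ depends on $\psi$ and $b$. Recall the pointwise inequality
$$|f(y)-f(y')|\leq C|y-y'|\,\big(\MM|\nabla f|(y)+\MM|\nabla f|(y')\big),$$
and note that $\MM a_t\leq C(1+\MM a)$. It follows that for $K\geq1$,
\begin{equation}\label{lip}
|\nabla f|\leq a_t^{1/2}\quad\Longrightarrow\quad f\text{ is }CK^{1/2}\text{-Lipschitz on }\{\MM a\leq K\}.
\end{equation}

\begin{lem}\label{slices}
Consider an admissible sequence for which $S$ converges to $\Pi$ in $D_3\times D_3$. Fix $K,\Lambda\geq1$, let $e^{-\Lambda/\sigma}\leq\rho_0\leq\sigma$, and set
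$$S_y:=\{z\in D_1:\dist((y,z),S)\leq\rho_0\}.$$
For large $k$ and all $y,y'\in D_{3/2}\cap\{\MM a\leq K\}$, the following hold, with $C$ depending on $K$ and $\Lambda$.
\begin{enumerate}
\item[(i)] $S_y\neq\emptyset$, and $\dist(z,S_y)\leq C\dist((y,z),S)$ for $z\in D_1$.
\item[(ii)] The Hausdorff distance from $S_y$ to $S_{y'}$ is at most $C(\sqrt\sigma|y-y'|+\rho_0)$.
\item[(iii)] If $\rho\to0$, $\rho/\rho_0\to\infty$, $z\to0$, and $(S_y-z)/\rho$ converges locally to $Z$, then $(S-(y,z))/\rho$ converges locally to $\R^2\times Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\rho_0\leq\rho\leq10^{-2}$, and that $(y_1,z_1)\in S$ lies within $\rho$ of $(y,z)$. Take $z_0=z$, $b=\frac1{10}$, and $0\leq\psi\leq1$ equal to $1$ on $D_2$ and supported in $D_3$. By \eqref{adm}, $\langle\psi\rangle(y_1)\geq c\rho^\sigma\geq ce^{-\Lambda}$. On $D_\rho(y)$ we have $a_{b\rho}\leq CK$, so \eqref{dg} gives $\langle\psi\rangle(y)\geq\frac c2e^{-\Lambda}$. By \eqref{lip}, $\langle\psi\rangle(y')\geq\frac c4e^{-\Lambda}$ as long as $|y-y'|\leq c_1\rho/\sqrt\sigma$, with $c_1$ small.

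If $S$ were at distance more than $\rho/2$ from $\{y'\}\times D_{3\rho}(z)$, the gradient bound in \eqref{adm} would give $\langle\psi\rangle(y')\leq C\sigma$. Hence there is $z'\in D_{3\rho}(z)$ with $\dist((y',z'),S)\leq\rho/2$. Iterating this with $y'=y$ until the distance falls below $\rho_0$ proves (i). Taking $\rho=\max\{\rho_0,\sqrt\sigma|y-y'|/c_1\}$ and then using (i) proves (ii).

In (iii), the rescaled maps satisfy $\sigma\int_{B_R}\tau\leq C\sigma e^\Lambda KR^2\to0$. By $\dv T=0$, the limit of their energy measures is invariant under horizontal translations. So is its support, which is the limit of the rescaled singular sets. By (i), its slice at $y=0$ is $Z$.
\end{proof}

\subsection{Choice of a slice}
Consider a thin sequence. Fix $\Lambda\geq1$, and put $\rho_0:=e^{-\Lambda/\sigma}$ and $\rho_1:=\rho_0/\sigma$. Constants may now depend on $\Lambda$.

Choose $\delta_k\to0$ so slowly that $S\subset\{|z|<\delta_k/4\}$ in $D_3\times D_3$ and $H(y):=\int_{D_{\delta_k}}e|z|^2dz$ tends to zero in $L^1(D_2)$. By Proposition \ref{jac} and the maximal inequality, there are $\epsilon_k\to0$ such that
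$$\GG:=\{y\in D_{3/2}:\MM\big((|a-\kappa|+|E-\theta|+H)1_{D_2}\big)(y)\leq\epsilon_k\}$$
satisfies $|D_{3/2}\setminus\GG|\to0$. Lemma \ref{slices} applies on $\GG$ with $K=\kappa+1$.

Let $y\in\GG$. Near each point of $S_y$ there is a ball of radius $\rho_0$ with $\mu$-measure at least $c\rho_0^2$. The bound on $E$ therefore shows that a maximal $4\rho_0$-separated set $Z_y\subset S_y$ has at most $N=N(\Lambda)$ points. Similarly, a point $z\in S_y$ with $|z|\geq4\rho_0$ forces $\MM H(y)\geq c|z|^2/\sigma$. Hence
\begin{equation}\label{height}
\sup_{y\in\GG}\ \sup_{z\in S_y}|z|=o(\sqrt\sigma).
\end{equation}

Let $I(y)$ be the set of integers $l\geq0$ such that $2^l\leq t'/t<2^{l+1}$ for two distances $t'\geq t\geq\rho_1$ between points of $S_y$. Comparing with $Z_y$, we see that $\#I(y)\leq3N^4$. Along a subsequence, the measures of the sets $\{y\in\GG:l\in I(y)\}$ converge for each $l$, and their limits are summable. We can therefore choose a fixed $l_0$ and $l_k\to\infty$ such that
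$$U:=\{y\in\GG:I(y)\cap[l_0,l_k]\neq\emptyset\}$$
has measure as small as we please. We arrange that $|\{\MM1_U>\frac12\}|\leq1$.

Next we localize the smallness of $Q(X^s)$, for $s$ in a fixed basis. Choose $\epsilon_k'\to0$ with $Q(X^s)=o(\epsilon_k')$. We claim that for $y\in D_1$ outside a set of measure $o(1)$,
\begin{equation}\label{locjac}
Q(X^s,Y)^2\leq\epsilon_k'\,\ell^2\,Q(Y)\quad\text{for all }\ell\leq1\text{ and }Y\text{ supported in }D_\ell(y)\times D_2.
\end{equation}
Indeed, if \eqref{locjac} fails, we can normalize $Y$ so that $Q(X^s,Y)=Q(Y)>\epsilon_k'\ell^2$. For finitely many such fields $Y_i$ over disjoint disks, the inequality $Q(X^s-\sum Y_i)\geq0$ gives $\epsilon_k'\sum\ell_i^2\leq Q(X^s)$. The claim follows from Vitali's lemma.

We now fix $y_k\in\GG\cap D_1$ satisfying \eqref{locjac} and
\begin{equation}\label{typ}
E(y_k)\leq\theta+\epsilon_k,\qquad\MM1_{D_{3/2}\setminus\GG}(y_k)\to0,\qquad\MM1_U(y_k)\leq\tfrac12.
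\end{equation}
Write $Z_{y_k}=\{z_1,z_2,\dots\}$. We may assume that the number of points is constant, and that all ratios among $\rho_1$ and the distances $|z_i-z_{i'}|$ converge in $[0,\infty]$.

\subsection{The splitting of a cluster}
Let $h$ be one of the distances $|z_i-z_{i'}|$, with $h/\rho_1\to\infty$. The sets $(S_{y_k}-z_i)/h$ converge locally to a finite set $\{w_\alpha\}$ of at least two points. Fix $\delta\in(0,1)$ such that the disks $D_{10\delta}(w_\alpha)$ are disjoint. Let $q_\alpha$ be the degree of $u(y_k,\cdot)$ on the circle $z_i+h\,\partial D_{4\delta}(w_\alpha)$. By \eqref{adm} and Lemma \ref{slices}(i) it is bounded, so we may take it independent of $k$.

\begin{lem}\label{node}
We have $\big(\sum_\alpha q_\alpha\big)^2=\sum_\alpha q_\alpha^2$.
\end{lem}

\begin{proof}
Let $L:=h/\sqrt\sigma$. By \eqref{height}, $L\to0$, and $e^{-\Lambda}\leq L^\sigma\leq1$. Magnify by $1/L$ about $(y_k,z_i)$, keep the same notation for the rescaled objects, and write $z=\sqrt\sigma\,w$. The function $a$ becomes $L^{-\sigma}a(y_k+Ly)$. It is therefore $L^1(D_1)$-close to a bounded constant, and in particular it is equi-integrable. By \eqref{typ}, $0\in\GG$ and $|D_1\setminus\GG|\to0$. By \eqref{locjac}, $Q(X^s,Y)\to0$ for fields $Y$ supported in $D_1\times D_1$ with $Q(Y)$ bounded.

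Let $\Sigma_y$ be the set $S_y$ in the variable $w$. By Lemma \ref{slices}(ii), the Hausdorff distance from $\Sigma_y$ to $\Sigma_{y'}$ is at most $C|y-y'|+o(1)$ on $\GG$. So for small $r_0$ and $y\in\GG\cap D_{r_0}$, the part of $\Sigma_y$ in any fixed disk eventually lies in $\bigcup D_\delta(w_\alpha)$, and it meets each $D_\delta(w_\alpha)$. We call the blow-up at scale $\sqrt\sigma$ about $(y,0)$, for a sequence of such points $y$, a \emph{transverse blow-up}. By Lemmas \ref{slices}(iii) and \ref{far}, its limit is a horizontally invariant configuration of finitely many vortices inside the disks $\overline D_\delta(w_\alpha)$.

\emph{Step 1: removing necks.} Over points outside $\GG$, the set $S$ may join different disks, and we cut these points out. Let
$$\mathcal{A}:=\bigcup_\alpha\{4\delta\leq|w-w_\alpha|\leq5\delta\}.$$
Let $\chi_*\geq0$ equal $1$ on the $\delta$-neighborhood of $\mathcal{A}$, with support in its $2\delta$-neighborhood. From now on, $\langle\cdot\rangle$ is formed with $\rho=\sqrt\sigma$, $b=2\delta$, $z_0=0$, and we write $\hat a:=a_{b\rho}$.

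If $S$ comes within $\frac12\delta\sqrt\sigma$ of $\{y\}\times\sqrt\sigma\mathcal{A}$, then $\langle\chi_*\rangle(y)\geq c_2>0$ by \eqref{adm}. On the other hand, transverse blow-up shows that $\langle\chi_*\rangle\to0$ uniformly on $\GG\cap D_{r_0}$. Let $\zeta:=\beta(\langle\chi_*\rangle)$, where $\beta$ is a smooth cutoff equal to $1$ on $[0,c_2/4]$ and to $0$ on $[c_2/2,\infty)$. By \eqref{dg} and \eqref{adm},
\begin{equation}\label{zeta}
|\nabla\zeta|\leq C\min\{\hat a^{1/2},\sigma^{-1/2}\},\qquad|j|\leq C\sigma^{-1/2}\ \text{ on }\{\zeta>0\}\times\sqrt\sigma\mathcal{A}.
\end{equation}
Moreover, $\zeta=1$ on $\GG\cap D_{r_0}$.

On $\{\zeta>0\}$, the degree $q_\alpha(y)$ of $u(y,\cdot)$ on $\sqrt\sigma\,\partial D_{4\delta}(w_\alpha)$ is bounded and locally constant. Thus $|\nabla(\zeta q_\alpha(\cdot))|\leq C\hat a^{1/2}$. By \eqref{lip}, after decreasing $r_0$ we have $q_\alpha(y)=q_\alpha$ on $\GG\cap D_{r_0}$.

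\emph{Step 2: the centers of mass.} Let $0\leq\chi_\alpha(w)\leq1$ equal $1$ on $D_{4\delta}(w_\alpha)$, with support in $D_{5\delta}(w_\alpha)$. By \eqref{dg}, the functions $\langle\chi_\alpha\rangle$ and $\langle w\chi_\alpha\rangle$ are bounded in $H^1(D_{r_0})$. They converge in $L^2$ to limits $\omega_\alpha$ and $P_\alpha$, and $\omega_\alpha\geq c>0$ by \eqref{adm}.

For a vertical unit vector $v$, define a horizontal vector field $m_\alpha^v$ and a function $E_\alpha$ by
$$m_\alpha^v\cdot e_b:=\sqrt\sigma\int\chi_\alpha G(e_b,v)\,dz,\qquad E_\alpha:=\sigma\int_{\mathrm{spt}\chi_\alpha}e\,dz,$$
so that $|m_\alpha^v|\leq C(E_\alpha a)^{1/2}$. Since $\langle\chi_*\rangle$ is bounded and tends to zero in measure, the $\mu$-measure of $D_r\times\sqrt\sigma\mathcal{A}$ tends to zero for $r<r_0$. We apply \eqref{slice} with $\psi=\sigma\chi_\alpha$ and with $\psi=\sigma(w\cdot v)\chi_\alpha$. The terms containing derivatives of $\chi_\alpha$ vanish in the limit, and we find that
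\begin{equation}\label{flux}
\omega_\alpha\text{ is constant},\qquad m_\alpha^v\to-\nabla(P_\alpha\cdot v)\ \text{ in distributions}.
\end{equation}

\emph{Step 3: two equations for $P_\alpha$.} For $\varphi\in C_c^\infty(D_{r_0})$, let $Y:=\sqrt\sigma\,\zeta\varphi\chi_\alpha v$. Averages of $E_\alpha$ at scale $\sqrt\sigma$ are bounded by \eqref{adm}, so $\int\hat aE_\alpha\leq C$ by Fubini's theorem. Hence \eqref{cost} and \eqref{zeta} give $Q(Y)\leq C$. Also, by the equi-integrability of $a$,
\begin{equation}\label{drop}
\int|\nabla(\zeta\varphi)-\nabla\varphi|\,|m_\alpha^v|\leq C\Big(\int\hat aE_\alpha\Big)^{1/2}\Big(\int_{D_{r_0}\setminus\GG}a\Big)^{1/2}\to0.
\end{equation}
Below, derivatives of $\chi_\alpha$ are taken in $w$. By \eqref{pair},
$$o(1)=Q(X^s,Y)=2\int s\nabla(\zeta\varphi)\cdot m_\alpha^v\,dy-\int\zeta\varphi\,(G:s)\,\partial_v\chi_\alpha\,dydz+o(1).$$
The integral of $\tau$ over $\{y\}\times\sqrt\sigma\mathcal{A}$ is bounded on $\{\zeta>0\}$ by \eqref{zeta}. It tends to zero on $\GG\cap D_{r_0}$, because transverse blow-ups have no horizontal component. So the last integral tends to zero, and \eqref{flux} and \eqref{drop} give $s:\nabla^2P_\alpha=0$ for every trace-free $s$. The Hessian of each component of $P_\alpha$ is thus a multiple of the identity, and the multiple is then constant. In other words,
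\begin{equation}\label{quad}
P_\alpha\text{ is a polynomial of degree at most two.}
\end{equation}

Next set $F_\alpha(y):=\int(e\,\nabla\chi_\alpha-G\nabla\chi_\alpha)\,dz$, keeping only the vertical components. This is bounded on $\{\zeta>0\}$. The first variation in the direction $Y$ reads
$$\int\zeta\varphi\,F_\alpha\cdot v=\int\nabla(\zeta\varphi)\cdot m_\alpha^v.$$
Therefore
\begin{equation}\label{force}
\zeta F_\alpha\rightharpoonup\Delta P_\alpha,\quad\text{a constant vector.}
\end{equation}

\emph{Step 4: the interaction.} For $y\in\GG\cap D_{r_0}$, each $\Sigma_y\cap D_\delta(w_\alpha)$ has diameter at most $Cr_0+o(1)$, while points in different disks are at least $8\delta$ apart. Take $r_0$ so small that the ratio of these numbers exceeds $2^{l_0+1}$. If also $y\notin U$, the definition of $U$ shows that
$$\diam(\Sigma_y\cap D_\delta(w_\alpha))\leq C2^{-l_k}+\rho_1/h\to0.$$
Let $\Omega$ be a Hausdorff limit of the sets $(\GG\setminus U)\cap D_{r_0/2}$. By \eqref{typ}, $\Omega$ has positive measure.

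Fix $y\in\Omega$, and let $y'_k\in\GG$ be any sequence converging to $y$. By Lemma \ref{slices}(ii), the transverse blow-up along $y_k'$ has exactly one vortex $f_\alpha$ in each disk, and by Step 1 its degree is $q_\alpha$. The functions $\langle\chi_\alpha\rangle$ and $\langle w\chi_\alpha\rangle$ are uniformly Lipschitz on $\GG$ by \eqref{lip}, so their values at $y_k'$ converge to $\omega_\alpha$ and $P_\alpha(y)$. It follows that $f_\alpha=P_\alpha(y)/\omega_\alpha$.

The stress tensor of $\sum q_\beta\,d\vartheta(w-f_\beta)$ is divergence-free away from the vortices. Computing its flux on a small circle about $f_\alpha$, we get
$$F_\alpha(y_k')\to-2\pi q_\alpha\sum_{\beta\neq\alpha}q_\beta\frac{f_\alpha-f_\beta}{|f_\alpha-f_\beta|^2}.$$
Since $y_k'$ was arbitrary and $|D_{r_0}\setminus\GG|\to0$, \eqref{force} shows that this limit equals $\Delta P_\alpha$. Pairing with $f_\alpha$ and summing, we arrive at
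$$\sum_\alpha\frac{P_\alpha(y)\cdot\Delta P_\alpha}{\omega_\alpha}=-\pi\Big(\big(\sum_\alpha q_\alpha\big)^2-\sum_\alpha q_\alpha^2\Big)\qquad\text{for }y\in\Omega.$$
By \eqref{quad}, this is a polynomial identity on a set of positive measure, so it holds for all $y$. Taking the Laplacian gives $\sum|\Delta P_\alpha|^2/\omega_\alpha=0$. Thus the left side vanishes, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thinthm}]
Group the distances $|z_i-z_{i'}|$ that are much larger than $\rho_1$ into levels of comparable size, with representatives $h_1\gg\dots\gg h_m$. Put $h_0:=1$ and $h_{m+1}:=\rho_1$. For $0\leq l\leq m$, divide $Z_{y_k}$ into classes $\mathcal{C}$ of points at mutual distance $O(h_{l+1})$, and choose $z_{\mathcal{C}}\in\mathcal{C}$. For a large fixed $C$, the annuli
$$\{Ch_{l+1}<|z-z_{\mathcal{C}}|<h_l/C\},$$
taken over all $l$ and $\mathcal{C}$, are disjoint and avoid $S_{y_k}$. Let $q_{\mathcal{C}}$ be the degree of $u(y_k,\cdot)$ on such an annulus.

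For $l=0$ there is one class, and its degree is $q$. By Lemma \ref{node} and induction, $\sum q_{\mathcal{C}}^2=q^2$ at every level. On a circle of radius $\rho$ and degree $q_{\mathcal{C}}$, H\"older's inequality gives $\int|j|^p\geq2\pi|q_{\mathcal{C}}|^p\rho^{1-p}$. Therefore
$$\theta+\epsilon_k\geq E(y_k)\geq(2\pi q^2-o(1))\sum_{l=0}^m\big((h_l/C)^\sigma-(Ch_{l+1})^\sigma\big)\to2\pi q^2(1-e^{-\Lambda}).$$
As $\Lambda$ is arbitrary, $\theta\geq2\pi q^2$. The reverse inequality is the statement $\kappa\geq0$ in Proposition \ref{jac}.
\end{proof}

\section{The Energy Concentration Varifold for Maps of Bounded Index}\label{gensec}

It remains to find thin sequences inside a general one. They appear at scales where the monotone quantity is nearly constant.

\begin{lem}\label{pinch}
Consider an admissible sequence that is stable in $B_{50}$, with $\mu\rightharpoonup\theta\,\Hd|_\Pi$ in $B_{50}$ and $\theta>0$. Suppose that
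\begin{gather}
\int_{B_1}\int_{B_{50}}G_{x'}(x'-x,x'-x)\,dx'\,d\mu(x)\leq C,\label{H1}\\
\int_{B_{10}}(\theta-\Theta(x,\sigma))_+\,d\mu(x)\to0.\label{H2}
\end{gather}
Then $\theta\in2\pi\mathbb{N}$.
\end{lem}

\begin{proof}
By Chebyshev's inequality, the inner integral in \eqref{H1} is bounded at three points that converge to affinely independent points of $\Pi$. After rigid motions tending to the identity, these three points lie on $\Pi$. Taking differences, we get $\int_{B_{40}}\tau+G(z,z)\leq C$.

Test $\dv T=0$ with $\varphi(y)\chi(z)|z|^2z$, for nonnegative cutoffs $\varphi,\chi$ equal to $1$ on $D_3$. Where $\chi=1$, the integrand is at least
$$2\varphi e|z|^2-2\varphi G(z,z)-C(\tau G(z,z))^{1/2}.$$
Where $\chi\neq1$, it is bounded by \eqref{adm}. Thus $\int_{D_3\times D_3}e|z|^2\leq C$.

Choose $\delta_k\to0$ with $\delta_k\geq\sigma^{1/4}$ and $S\subset\{|z|\leq\delta_k/4\}$ in $B_{10}$. Let $\chi_k(z)$ be a standard cutoff equal to $1$ on $D_{\delta_k/2}$ and supported in $D_{\delta_k}$. Set
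$$m_0:=\sigma\int\chi_ke\,dz,\qquad m_1:=\sqrt\sigma\int\chi_ke\,z\,dz,\qquad m_2:=\int\chi_ke|z|^2dz.$$
In each case, \eqref{slice} expresses the gradient as the divergence of a term tending to zero in $L^1$, plus a term bounded in $L^1$. We apply Lemma \ref{const}, using $|m_1|^2\leq m_0m_2$ for the function $m_1$. All three functions converge in $L^1(D_2)$, with $m_0\to\theta/2$ and $m_1\to\frac\theta2f$ for some $f\in BV$. By \eqref{adm}, $E\to\theta$ in $L^1(D_2)$ as well.

We claim that $m_2-|m_1|^2/m_0\to0$ in measure on $D_1$. Call $x$ \emph{full} if $\Theta(x,\sigma)\geq\theta-\epsilon_k$. By \eqref{H2}, for suitable $\epsilon_k\to0$ the points that are not full have $\mu$-measure $o(1)$. Fix $K$. Outside a set of measure $C/K+o(1)$, a point $y\in D_1$ has the following properties:
\begin{itemize}
\item $\MM a(y)\leq K$ and $E(y)\leq\theta+1$;
\item the average of $|E-\theta|$ over $D_{2\sigma}(y)$ is $o(1)$;
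\item the points over $D_\sigma(y)$ that are not full have $\mu$-measure $o(\sigma^2)$.
\end{itemize}
Use Lemma \ref{slices} with $\rho_0=\sigma/4$, and let $z,z'\in S_y$. By \eqref{adm}, there is a full point $x$ within $\sigma/2$ of $(y,z)$. The ball $B_\sigma(x)$ then carries all but $o(\sigma^2)$ of the mass lying over its horizontal projection, which contains $D_{\sigma/2}(y)$. There is also mass at least $c\sigma^2$ within $\sigma/2$ of $(y,z')$. Hence $|z-z'|\leq2\sigma$.

Pick $z_y\in S_y$. By Lemma \ref{slices}(i) and \eqref{adm}, $e|z-z_y|^2\leq C$ on the slice wherever $|z-z_y|\geq4\sigma$. So at $y$,
$$m_2-|m_1|^2/m_0\leq\int\chi_ke|z-z_y|^2dz\leq C\sigma+C\delta_k^2.$$
Since $K$ is arbitrary, the claim follows. As a consequence, for every affine map $\ell$,
$$\int\chi_ke\,|z-\sqrt\sigma\,\ell(y)|^2dz\to\frac\theta2|f-\ell|^2\quad\text{in }L^1(D_1).$$

A planar $BV$ function is $L^2$-differentiable almost everywhere \cite[Section 6.1]{EG}. We can therefore choose $y_0\in D_1$ and $\ell$ such that $\int_{D_t(y_0)}|f-\ell|^2=o(t^4)$, and such that the weak limit of $a\,dy$ has mass $O(t^2)$ in $D_t(y_0)$. Take the graph of $\sqrt\sigma\,\ell$ as the new horizontal plane. This replaces $\tau$ by a quantity at most $C(\tau+\sigma e)$. Now magnify about $(y_0,\sqrt\sigma\,\ell(y_0))$ by $1/t_k$, where $t_k\to0$ sufficiently slowly and $\delta_k/t_k\to0$.

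The new sequence is thin, with the same $\theta$. Indeed, the first condition in \eqref{thin} follows from the choice of $y_0$. For the second, the region $\{\chi_k=1\}$ contributes $o(1)$ by the choice of $\ell$, and the rest of $D_R\times D_\delta$ contributes at most $C_R\delta^2$ by \eqref{adm}. Theorem \ref{thinthm} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
At $\|V\|$-almost every point, $V$ has a tangent plane and a density $\theta>0$. Blowing up at such a point slowly enough, we obtain maps on $B_{10}\subset\R^4$, with metrics converging smoothly to the Euclidean one, such that $\mu\rightharpoonup\theta\,\Hd|_\Pi$ and \eqref{indbd} still holds.

The density ratios at points of $\Pi$ converge to $\theta$ at every radius. Applying \eqref{mono} at three such points gives $\sigma\int_{B_4}\tau\to0$. By \eqref{slice} and Lemma \ref{const}, $E\to\theta$ in $L^1(D_1)$; here the metric contributes errors that tend to zero in the dual of $C^1_c$.

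Fix $\gamma\in(0,1)$. For dyadic $r\in[e^{-2\gamma/\sigma},e^{-\gamma/\sigma}]$, and with $d_x:=\dist(x,\cdot)$, set
$$W_r(x):=r^{p-6}\int_{B_{100r}(x)}d_x^2\,G(\nabla d_x,\nabla d_x)+\sigma^{-1/2}\big(\tilde\Theta(x,100r)-\tilde\Theta(x,\sigma r/2)\big).$$
By \eqref{mono}, $\sum_rW_r(x)\leq C/\sigma$. There are about $\gamma/\sigma$ values of $r$, so we can choose one with $\int_{B_2}W_r\,d\mu\leq C/\gamma$.

Little energy lies farther than $r$ from $S$. By Proposition \ref{grad} and \eqref{mink}, for every $\delta>0$,
$$\mu(B_2\cap\{r<\dist(\cdot,S)\leq\delta\})\leq C\sigma\log(1/r)+C\delta^{1/2}.$$
On $\{\dist(\cdot,S)>\delta\}$, the density of $\mu$ is bounded. Since the limit measure is singular, the mass of this set in $B_2$ tends to zero. Hence $\mu(B_2\cap\{\dist(\cdot,S)>r\})\leq C\gamma+o(1)$, with $C$ independent of $\gamma$.

Let $\mathcal{Z}_R:=D_{Rr}(y)\times D_1$. Unstable cylinders that are pairwise disjoint number at most $\ind(u)$. So the set of $y$ for which $u$ is unstable in $\mathcal{Z}_{300}$ has measure at most $C\ind(u)r^2$, which tends to zero by \eqref{indbd}. By Fubini's theorem and Chebyshev's inequality, we can choose $y=y_k\in D_{1/2}$ such that $u$ is stable in $\mathcal{Z}_{300}$ and
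\begin{gather}
\int_{D_{300r}(y)}|E-\theta|=o(r^2),\qquad\sigma\int_{\mathcal{Z}_{300}}\tau=o(r^2),\label{y1}\\
\int_{\mathcal{Z}_{300}}W_r\,d\mu\leq C(\gamma)r^2,\qquad\mu(\mathcal{Z}_1\cap\{\dist(\cdot,S)>r\})\leq C\gamma r^2.\label{y2}
\end{gather}

Blow up at scale $r$, in normal coordinates, about any sequence of singular points in $\mathcal{Z}_2$. The result is admissible. By \eqref{y1} and \eqref{adm}, over $D_{200}$ its limit measure is a finite sum of horizontal planes with constant densities. One of these is $\Pi$, with some density $\theta'>0$. By the second term of $W_r$, the limiting density ratios at points of $\Pi$ are constant for radii up to $100$. So no other plane meets $B_{50}$, and \eqref{H2} holds for $\theta'$. The first term of $W_r$ gives \eqref{H1}. By Lemma \ref{pinch}, $\theta'\in2\pi\mathbb{N}$.

Finally, let $x_1,\dots,x_N$ be a maximal $20r$-separated subset of $S\cap\mathcal{Z}_2$. By \eqref{y1}, $N$ is bounded, and we may take it constant. Let $\theta_i\in2\pi\mathbb{N}$ be the density found at $x_i$. By the previous paragraph, the $x_i$ are at least $49r$ apart. The balls $B_{22r}(x_i)$ are thus disjoint, and they cover $\mathcal{Z}_1\cap\{\dist(\cdot,S)\leq r\}$. Also,
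$$\mu(\mathcal{Z}_1\cap B_{22r}(x_i))=(\theta_i+o(1))\,\pi r^{2+\sigma}.$$
Together with \eqref{y1} and \eqref{y2}, this gives $|\theta-r^\sigma\sum\theta_i|\leq C\gamma+o(1)$. Since $e^{-2\gamma}\leq r^\sigma\leq1$, we conclude that $\dist(\theta,2\pi\mathbb{Z})\leq C\gamma$. Letting $\gamma\to0$ proves the theorem.
\end{proof}

\section{Integrality for the Min-Max Maps}\label{mmsec}

We recall the construction of \cite{St3}. Let $F\geq0$ be the smooth potential used there, which vanishes exactly on $S^1$ and equals $\dist(\cdot,S^1)^2$ near it. On $W^{1,p}(M,\mathbb{C})$, consider
$$E_{p,\epsilon}(u):=\int_M|du|^p+\epsilon^{-p}F(u),\qquad c_{p,\epsilon}:=\inf_\Gamma\max_{y\in\overline D_1}E_{p,\epsilon}(\Gamma(y)).$$
The infimum is over continuous families $\Gamma$ such that $\Gamma(y)$ is the constant map $y$ for $y\in\partial D_1$. We use the following facts from \cite{St3} and \cite{Wa}, for $p<2$ close to $2$.
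\begin{enumerate}
\item[(a)] $E_{p,\epsilon}$ is $C^1$, and for small $\epsilon$ it satisfies the Palais-Smale condition at the level $c_{p,\epsilon}>0$.
\item[(b)] As $\epsilon\to0$, $c_{p,\epsilon}$ increases to a limit $c_p(M)$, and $C^{-1}\leq(2-p)c_p(M)\leq C$.
\item[(c)] For fixed $p$, critical points of bounded energy subconverge strongly in $W^{1,p}$, as $\epsilon\to0$, to a stationary $p$-harmonic map $u:M\to S^1$. Their energies converge to $\int|du|^p$.
\end{enumerate}
Define $\ind$ for critical points of $E_{p,\epsilon}$ by inner variations, as in the introduction.

\begin{lem}\label{index}
For small $\epsilon$, there is a critical point of $E_{p,\epsilon}$ at the level $c_{p,\epsilon}$ with $\ind\leq2$.
\end{lem}

\begin{proof}
Let $\mathcal{K}$ be the compact set of critical points at this level. For a minimizing sequence of families $\Gamma_l$, let $\mathcal{L}(\Gamma)$ be the set of subsequential limits of maps $\Gamma_l(y_l)$ whose energy tends to $c_{p,\epsilon}$. By (a) and the min-max principle \cite{Gh}, $\mathcal{L}(\Gamma)\cap\mathcal{K}\neq\emptyset$ for every such sequence.

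Suppose that every $u\in\mathcal{K}$ has index at least three. Choose fields $X_1,X_2,X_3$ spanning a negative subspace for $u$, and let $\Phi_v$ be the time-one flow of $\sum v_iX_i$. There are $t,\lambda>0$ and a neighborhood $\mathcal{U}$ of $u$ with the following property. For $w\in\mathcal{U}$, the function $f_w(v):=E_{p,\epsilon}(w\circ\Phi_v^{-1})$ has uniformly bounded gradient and Hessian at most $-\lambda$ on $\{|v|\leq4t\}$. It attains its maximum at a point $v(w)$ with $|v(w)|\leq t$, depending continuously on $w$. Let $\beta$ be a continuous cutoff supported in $\mathcal{U}$, with $0\leq\beta\leq1$ and $\beta(u)>0$.

Consider the compact set of $y$ where $\Gamma_l(y)\in\mathrm{spt}\,\beta$. Since $2<3$, we can choose on it a continuous map $v_l$ to $\R^3$ with $|v_l|\leq1/l$ and $v_l(y)\neq v(\Gamma_l(y))$. Let $\nu_l(y)$ be the unit vector pointing from $v(\Gamma_l(y))$ to $v_l(y)$. With $\beta=\beta(\Gamma_l(y))$, set
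$$\Gamma_l'(y):=\Gamma_l(y)\circ\Phi^{-1}_{\beta(v_l+t\nu_l)}.$$
This is again an admissible family. By concavity along the ray from the maximum point,
$$E_{p,\epsilon}(\Gamma_l'(y))\leq E_{p,\epsilon}(\Gamma_l(y))+C/l-\tfrac12\lambda t^2\beta^2.$$
So $\Gamma_l'$ is minimizing, and $\mathcal{L}(\Gamma')\subset\mathcal{L}(\Gamma)\cap\{\beta=0\}$. Finitely many of the sets $\{\beta>0\}$ cover $\mathcal{K}$. Applying the corresponding deformations in turn gives a minimizing sequence with $\mathcal{L}\cap\mathcal{K}=\emptyset$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minmax}]
Let $u_p$ be a limit, as $\epsilon\to0$, of the critical points from Lemma \ref{index}. By (c), the convergence is strong and the potential energy tends to zero. The second inner variations therefore converge to $pQ$ on each finite-dimensional space of vector fields, so $\ind(u_p)\leq2$. By (b), Theorem \ref{main} applies along any sequence $p_k\uparrow2$. If $b_1(M)=0$, then $h=0$ in \eqref{limit}, and the lower bound in (b) gives $V\neq0$.
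\end{proof}

\section{Appendix: Gradient Bounds and Strong Constancy}

\subsection{Proof of Proposition \ref{grad}}
We first bound $d^*j$ and $dj$ in $W^{-1,8/7}(B_{3/2})$.

The equation gives $d^*j=d^*R$, where $R:=j-|j|^{p-2}j$. Since $|R|\leq C\sigma(1+|j|^{5/4})$ and $p\geq\frac32$,
$$\|R\|_{L^{8/7}}\leq C\sigma\big(1+\|j\|_{L^p}^{5/4}\big)\leq C\sigma\cdot\sigma^{-5/6}\leq C.$$

For $dj$, let $v$ be the mollification of $u$ at scale $\epsilon:=\frac1{10}e^{-1/\sigma}$. We have $|dv|\leq C/\epsilon$ and $\|u-v\|_{L^p}\leq C\epsilon\|du\|_{L^p}$. Hence the Ginzburg-Landau energy of $v$ on $B_{7/4}$ satisfies
$$E_\epsilon(v)\leq C\epsilon^{-\sigma}\int|du|^p\leq C|\log\epsilon|.$$
By the Jacobian estimate of Jerrard and Soner \cite{JS}, such a bound implies that $d(v^1dv^2-v^2dv^1)$ is bounded in the dual of $C^{1/2}_c$, and so in $W^{-1,8/7}$. Writing $\xi\times\xi':=\xi^1\xi'^2-\xi^2\xi'^1$, we have
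$$u\times du-v\times dv=(u-v)\times(du+dv)+d(v\times u).$$
Since $|u-v|\leq2$, H\"older's inequality bounds the first term on the right in $L^{8/7}$ by $C\epsilon^{1/4}\sigma^{-2}\leq C$. The second term is exact. This proves the bound for $dj$.

By interior $L^{8/7}$ estimates for the Hodge Laplacian, on $B_1$ the form $j$ is the sum of a form bounded in $L^{8/7}$ and a form in the kernel of the Hodge Laplacian. By \eqref{mono}, the same holds after rescaling any small ball to unit size. For $x\in B_1$, put
$$b(\rho):=\rho\Big(\rho^{-4}\int_{B_\rho(x)}|j|^{8/7}\Big)^{7/8}.$$
The decomposition gives $b(t\rho)\leq Ct\,b(\rho)+C(t)$ for $t\leq\frac12$. Fixing $t$ with $Ct\leq t^{1/2}$ and iterating, we find
$$b(\rho)\leq C+C\rho^{1/2}\sigma^{-1/p}.$$
On $B_d(x)$, $j$ is the differential of a $p$-harmonic function. The interior gradient estimate \cite{To} is uniform for $p\in[\frac32,2]$, and by the usual interpolation it holds with the $L^{8/7}$ norm on the right. It gives $|j(x)|\leq Cb(d/2)/d$, as required. \qed

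\subsection{Proof of Lemma \ref{const}}
Multiply the measures $F_{k,\alpha}$ by a cutoff and convolve with the fundamental solution of $\mathcal{P}$. On a smaller disk this gives $f_k=h_k+f_k'+f_k''$, where $\mathcal{P}h_k=0$, the term $f_k'$ comes from $|\alpha|\leq1$, and $f_k''$ comes from $|\alpha|=2$.

The kernels defining $f_k'$ are locally integrable, so $f_k'$ is precompact in $L^1_{loc}$. The functions $f_k''$ tend to zero in distributions, and they tend to zero in measure by the weak $(1,1)$ inequality for Calder\'on-Zygmund operators. The $h_k$ are bounded as distributions, hence precompact in $C^\infty_{loc}$ by ellipticity. This proves the first assertion. If $f_k\ge 0$, then convergence in measure together with convergence of $\int\varphi f_k$ for cutoffs $\varphi\geq0$ gives convergence in $L^1_{loc}$, by Scheff\'e's lemma. \qed

\begin{thebibliography}{DDMR}

\bibitem[Al1]{Al1} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

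\bibitem[Al2]{Al2} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986).

\bibitem[BGH]{BGH} M. Badran, M. A. M. Guaraco, A. Halavati, \emph{Integral curvature estimates and geodesic limits for stable abelian Higgs fields}, arXiv:2609.21893.

\bibitem[Ch]{Ch} D. R. Cheng, \emph{Asymptotics for the Ginzburg-Landau equation on manifolds with boundary under homogeneous Neumann condition}, J. Funct. Anal. 278 (2020).

\bibitem[CM]{CM} M. Comte, P. Mironescu, \emph{Remarks on nonminimizing solutions of a Ginzburg-Landau type equation}, Asymptotic Anal. 13 (1996).

\bibitem[CJ]{CJ} A. Contreras, R. L. Jerrard, \emph{Nearly parallel vortex filaments in the 3D Ginzburg-Landau equations}, Geom. Funct. Anal. 27 (2017).

\bibitem[DDMR]{DDMR} J. D\'avila, M. del Pino, M. Medina, R. Rodiac, \emph{Interacting helical vortex filaments in the three-dimensional Ginzburg-Landau equation}, J. Eur. Math. Soc. 24 (2022).

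\bibitem[EG]{EG} L. C. Evans, R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem[Gh]{Gh} N. Ghoussoub, \emph{Duality and Perturbation Methods in Critical Point Theory}, Cambridge Univ. Press, 1993.

\bibitem[HT]{HT} J. E. Hutchinson, Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals-Cahn-Hilliard theory}, Calc. Var. 10 (2000).

\bibitem[JS]{JS} R. L. Jerrard, H. M. Soner, \emph{The Jacobian and the Ginzburg-Landau energy}, Calc. Var. 14 (2002).

\bibitem[Le]{Le} N. Q. Le, \emph{On the second inner variations of Allen-Cahn type energies and applications to local minimizers}, J. Math. Pures Appl. 103 (2015).

\bibitem[LR]{LR} F.-H. Lin, T. Rivi\`ere, \emph{Complex Ginzburg-Landau equations in high dimensions and codimension two area minimizing currents}, J. Eur. Math. Soc. 1 (1999).

\bibitem[LZ]{LZ} Y. Liu, L. Zhao, \emph{Stable solutions of the Ginzburg-Landau equation}, arXiv:2612.09577.

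\bibitem[MN]{MN} F. C. Marques, A. Neves, \emph{Morse index and multiplicity of min-max minimal hypersurfaces}, Camb. J. Math. 4 (2016).

\bibitem[NV]{NV} A. Naber, D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).

\bibitem[PS]{PS} A. Pigati, D. Stern, \emph{Quantization and non-quantization of energy for higher-dimensional Ginzburg-Landau vortices}, Ars Inven. Anal. (2023), Paper No. 3.

\bibitem[Se]{Se} S. Serfaty, \emph{Stability in 2D Ginzburg-Landau passes to the limit}, Indiana Univ. Math. J. 54 (2005).

\bibitem[St1]{St1} D. Stern, \emph{A natural min-max construction for Ginzburg-Landau functionals}, arXiv:1612.00544.

\bibitem[St2]{St2} D. Stern, \emph{Energy concentration for min-max solutions of the Ginzburg-Landau equations on manifolds with $b_1(M)\neq0$}, arXiv:1704.00712.

\bibitem[St3]{St3} D. Stern, \emph{$p$-Harmonic maps to $S^1$ and stationary varifolds of codimension two}, Calc. Var. 59 (2020).

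\bibitem[To]{To} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984).

\bibitem[Wa]{Wa} C. Wang, \emph{Limits of solutions to the generalized Ginzburg-Landau functional}, Comm. Partial Differential Equations 27 (2002).

\end{thebibliography}

\end{document}
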